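# Finite-time blow-up for the Whitham equation with surface tension and the critical fractional KdV equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct $H^\infty$ solutions that blow up in finite time for the Whitham equation with any positive surface tension, and for the $L^2$-critical fractional KdV equation. The amplitude grows like $(T-t)^{-1/2}$, as a solitary wave of width proportional to $T-t$ collapses at a single point. The mass can be arbitrarily close to the ground state mass, below which the energy norm stays bounded. This establishes the existence of the critical blow-up conjectured by Linares–Pilod–Saut, Klein–Saut and Klein–Linares–Pilod–Saut.

## 1. Introduction

Kalisch and Pilod [KP] proved local well-posedness for the full-dispersion Boussinesq system with surface tension. Its one-way counterpart, equation (1.4) in [KP], is the capillary Whitham equation
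$$u_t+\mathcal W(D)u_x+uu_x=0,\qquad \mathcal W(\xi)=\Big((1+\beta\xi^2)\frac{\tanh\xi}{\xi}\Big)^{1/2},\quad \beta>0. \tag{1.1}$$
At high frequency it behaves like the $L^2$-critical case $\alpha=\frac12$ of the fractional KdV equation
$$u_t-D^\alpha u_x+uu_x=0,\qquad D=|\partial_x|. \tag{1.2}$$
Without surface tension, solutions of (1.1) can break. The basic question left by the local theory is whether smooth solutions can still become singular when surface tension is present. We show that they can.

### Previous results

* **Negative dispersion order.** Singularities form for (1.2) with $-1\le\alpha<0$ and for (1.1) with $\beta=0$. See Castro–Córdoba–Gancedo [CCG], Hur [H], Saut–Wang [SW] and Oh–Pasqualotto [OP].
* **Well-posedness.** Molinet, Pilod and Vento [MPV] proved global well-posedness of (1.2) for $\frac23<\alpha\le1$. They also proved local well-posedness in $H^s$, $s>\frac34$, for (1.1) and for $\alpha=\frac12$.
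* **Other critical equations.** Blow-up is known for the quintic KdV equation (Martel–Merle [MM], Martel–Merle–Raphaël [MMR]), including at a finite point (Martel–Pilod [MP2]). It is also known for the modified Benjamin–Ono equation (Martel–Pilod [MP1]). Kenig–Martel–Robbiano [KMR] obtained blow-up in finite or infinite time for nonlocal equations near quintic KdV. All these equations are well posed in their energy spaces, which is not known for (1.1).

Blow-up for $\alpha=\frac12$ was conjectured in [LPS, KS], and for (1.1) in [KLPS], with numerical support. To my knowledge, no singularity formation from $H^\infty$ data was known for (1.1) with $\beta>0$, or for (1.2) with any $\alpha>0$.

### Results

We treat both equations in the form
$$u_t+\partial_x(u^2-Wu)=0,\qquad Wu=D^{1/2}u+E*u. \tag{1.3}$$
Here $E$ is real, even and smooth away from $0$, and
$$|(x\partial_x)^jE(x)|\le C_j\langle x\rangle^{-3/2}\quad(j\ge0),\qquad \xi\widehat E\in L^\infty. \tag{1.4}$$
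Let $Q>0$ be the even ground state of $D^{1/2}Q+Q=Q^2$. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the $L^2$ norm and inner product. All functions are real-valued.

**Theorem 1.1.** *Assume (1.4). Let $\varphi\in L^2(\mathbb R)$ and $\ell,\delta>0$. There are $T\in(0,\delta)$ and a solution $u\in C^\infty([0,T);H^\infty(\mathbb R))$ of (1.3) of the form*
$$u(t,x)=\lambda(t)^{-1/2}Q\Big(\frac{x-x(t)}{\lambda(t)}\Big)+w(t,x)$$
*with the following properties.*

1. *As $t\uparrow T$, $\ \lambda(t)\sim\ell(T-t)$ and $x(t)\sim-2\sqrt{(T-t)/\ell}$.*
2. *$\sup_t\|w(t)\|_{L^\infty}<\infty$ and $\sup_t\|w(t)-\varphi\|<\delta$. Also $\lambda^s\|D^sw\|\to0$ as $t\uparrow T$, for every $s>0$.*
3. *$w(t)$ converges in $L^2$ to a function $u^*$ with a jump $u^*(0-)-u^*(0+)=\frac\ell2\int Q$.*

*In particular, for every $s>0$,*
$$\|u(t)\|_{L^\infty}\sim\frac{\|Q\|_{L^\infty}}{\sqrt{\ell(T-t)}},\qquad \|D^su(t)\|\sim\frac{\|D^sQ\|}{(\ell(T-t))^{s}}.$$

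**Corollary 1.2.**

(a) *Equation (1.1), for every $\beta>0$, and equation (1.2) with $\alpha=\frac12$ have $H^\infty$ solutions whose amplitude becomes infinite in finite time.*

(b) *For (1.3), the infimum of the $L^2$ norms of $H^\infty$ solutions that blow up in the energy space $H^{1/4}$ equals $\|Q\|$.*

(c) *For all $s<0$ and $\delta>0$, the $H^\infty$ data whose solutions blow up before time $\delta$ are dense in $H^s$.*

*Proof.* (a) If $E=0$, then $2u$ solves (1.2). If $W=\beta^{-1/2}\mathcal W(D)$, then $-2\sqrt\beta\,u(\sqrt\beta t,-x)$ solves (1.1). In the second case $\widehat E=e-\chi|\xi|^{1/2}$, where $\chi$ is a smooth cutoff and $|e^{(j)}|\lesssim\langle\xi\rangle^{-3/2-j}$. The kernel of $e$ satisfies (1.4) because $\partial_\xi^i(\partial_\xi\xi)^je\in L^1$. The kernel of $\chi|\xi|^{1/2}$ is $D^{1/2}$ of a Schwartz function, so it satisfies (1.4) too.

(b) Taking $\varphi=0$ gives the upper bound. For the lower bound, $\|u\|$ and $\frac12(Wu,u)-\frac13\int u^3$ are conserved. The sharp inequality $\int|u|^3\le\frac32\|Q\|^{-1}\|u\|\|D^{1/4}u\|^2$ of [FL] then bounds the $H^{1/4}$ norm when $\|u\|<\|Q\|$.

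(c) The concentrating term tends to $0$ in $H^s$ for $s<0$. Restart the solution at a time near $T$. ∎

The law $\lambda\approx T-t$ is that of the stable blow-up for quintic KdV [MMR]. We do not prove stability, and we do not treat $\alpha<\frac12$ or the two-way system of [KP].

### Method

Section 3 constructs an approximate solution whose error vanishes to infinite order at $t=T$. A term-by-term expansion is awkward, since $Q$ decays only like $|x|^{-3/2}$ and distant corrections act back on the soliton. We instead find a map that loses finitely many derivatives but gains a power of $T-t$. We mollify it in a way that changes it only by a flat error, and take a fixed point.

Section 4 shows that the linearized flow grows at most polynomially. The energy estimate for this flow fails by a logarithm, which we remove with a sum of corrections over dyadic scales. Section 5 controls higher derivatives with a modified energy, so that only the classical local theory is needed.

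Several ideas are borrowed. Solving backwards from the singularity and using compactness goes back to Merle [M]. Beating a polynomial loss with a very accurate ansatz follows [BW, KST]; see [K] for a recent conormal version. The use of the profile $P$ below comes from [MM, MMR, MP1]. The modified energy is in the spirit of [KP, HITW, MPV].

Throughout, $\chi$ is smooth and even, $0\le\chi\le1$, $\chi=1$ on $[-\frac12,\frac12]$, and $\operatorname{supp}\chi\subset[-\frac34,\frac34]$. We fix $p=\frac58$.

## 2. The ground state

We use the following results of Frank and Lenzmann [FL]. The ground state satisfies $Q\in H^{3/2}$ and $0<Q\lesssim\langle y\rangle^{-3/2}$. The operator
$$L=D^{1/2}+1-2Q$$
on $L^2$ has Morse index one, essential spectrum $[1,\infty)$, and kernel $\mathbb RQ'$.

Let $G=(1+D^{1/2})^{-1}$. Its kernel is $\int_0^\infty e^{-t}k_t\,dt$, where $0\le k_t(y)\lesssim t|y|^{-3/2}$ is the symmetric $\frac12$-stable density. So the kernel of $G$ is integrable and $O(|y|^{-3/2})$. By the Fourier transform,
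$$[y\partial_y,D^{1/2}]=-\tfrac12D^{1/2},\qquad [y\partial_y,G]=\tfrac12(G-G^2). \tag{2.1}$$

The identity $Q=G(Q^2)$ gives $Q\in H^\infty$. Induction on $i$ then gives $|\partial^iQ|\lesssim\langle y\rangle^{-3/2}$. Suppose $|(y\partial_y)^{j'}\partial^iQ|\lesssim\langle y\rangle^{-3/2}$ for all $i$ and all $j'\le j$. Then $|(y\partial_y)^{j+1}\partial^iQ|\lesssim\langle y\rangle^{-1/2}$, so $|(y\partial_y)^{j+1}\partial^i(Q^2)|\lesssim\langle y\rangle^{-2}$. By (2.1) the supposition holds for $j+1$. Hence
$$|Q^{(j)}(y)|\lesssim\langle y\rangle^{-3/2-j}\qquad(j\ge0).$$

Set
$$\mu=\int Q,\qquad P(y)=-\int_y^\infty\big(Q(s)+2sQ'(s)\big)\,ds.$$
Differentiating the family $cQ(c^2y)$ at $c=1$, and integrating by parts, we get
$$LP'=-Q,\qquad (P',Q)=0,\qquad P(-\infty)=\mu,\qquad P(+\infty)=0. \tag{2.2}$$

The next lemma is Weinstein's classical argument.

**Lemma 2.1.** *If $\eta\in H^{1/4}$ is orthogonal to $Q'$ and $P'$, then $(L\eta,\eta)\ge c\|\eta\|_{H^{1/4}}^2-C(\eta,Q)^2$, with $c>0$.*

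*Proof.* Suppose some $\theta\perp Q$ has $(L\theta,\theta)<0$. The form is then nonnegative on the $L$-orthogonal complement of $\theta$. This complement contains $P'$, and $(LP',P')=0$. Cauchy–Schwarz forces $LP'=0$, which is false.

So the form is nonnegative on $Q^\perp$. A null vector $\theta\in Q^\perp$ satisfies $L\theta\in\mathbb RQ$, and hence lies in the span of $Q'$ and $P'$. Since $\theta\mapsto\int Q\theta^2$ is weakly continuous on $H^{1/4}$, the form is coercive on $\{Q,Q',P'\}^\perp$. Splitting off the $Q$ component of $\eta$ finishes the proof. ∎

Write $|h|_{m,k}=\max_{j\le k}\sup_y\langle y\rangle^j|h^{(j)}(y)|/m(y)$.

**Lemma 2.2.** *Let $m=\langle y\rangle^{1/4}$, or $m=\langle\lambda y\rangle^{-p}$ with $0\le\lambda\le\lambda_0$. There is a linear operator $L^\dagger$, independent of $m$, such that $v=L^\dagger g$ satisfies*
$$Lv=g-qQ',\qquad q=(g,Q')/\|Q'\|^2,$$
*and, uniformly in $\lambda$,*
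$$|v|_{m,k}+|g-v|_{m\langle y\rangle^{-1/2},k}\lesssim|g|_{m,k+2}.$$

*Proof.* These weights satisfy
$$\frac{m(y')}{m(y)}\lesssim\Big(\frac{\langle y'\rangle}{\langle y\rangle}\Big)^{1/4}+\Big(\frac{\langle y\rangle}{\langle y'\rangle}\Big)^{p}.$$
Therefore
$$\int_{|y-y'|\ge\langle y\rangle/2}\frac{m(y)+m(y')}{|y-y'|^{3/2}}\,dy'\lesssim m(y)\langle y\rangle^{-1/2}.$$
Recall that $D^{1/2}h(y)=c\int(h(y)-h(y'))|y-y'|^{-3/2}dy'$. Split this integral, and the one defining $Gh$, at $|y-y'|=\langle y\rangle/2$. With (2.1) this gives
$$|Gh|_{m,k}\lesssim|h|_{m,k},\qquad |D^{1/2}h|_{m\langle y\rangle^{-1/2},k}\lesssim|h|_{m,k+1}. \tag{2.3}$$

Put $g_1=g-qQ'$. The function $2Q\,Gg_1$ lies in $L^2$. It is orthogonal to $Q'$ because $G(2QQ')=Q'$. Let $\phi\perp Q'$ solve $L\phi=2Q\,Gg_1$, and define $v=Gg_1+\phi$. Then $Lv=g_1$ and $v=G(g_1+2Qv)$.

Normalize $|g|_{m,k+1}=1$. Elliptic regularity gives $\|\phi\|_{H^{k+1}}\lesssim1$. Thus $|\partial^i(Qv)|\lesssim m$, and so $|\partial^iv|\lesssim m$, for $i\le k$.

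Suppose $|(y\partial_y)^{j'}\partial^iv|\lesssim m$ for $j'\le j$ and $i+j'\le k$. Then $|(y\partial_y)^{j+1}\partial^iv|\lesssim\langle y\rangle m$ for $i+j+1\le k$. Multiplication by $Q$ absorbs the factor $\langle y\rangle$, so the equation $v=G(g_1+2Qv)$ and (2.1) give the supposition for $j+1$.

Hence $|v|_{m,k}\lesssim|g|_{m,k+1}$. Finally apply (2.3) to $g-v=D^{1/2}v-2Qv+qQ'$. ∎

## 3. An approximate solution of infinite order

### 3.1. Variables and symbol classes

Put $b=\ell/2$. As time variable we use the distance $\tau\in(0,1]$ from the soliton to the blow-up point. Let $\kappa(\tau)\approx b\tau$ be the inverse speed of the soliton, to be determined. Set
$$T-t=\int_0^\tau\kappa,\qquad z=x+\tau,\qquad y=z/\kappa^2. \tag{3.1}$$
In the variables $(\tau,z)$, equation (1.3) reads
$$u_\tau+\partial_z\big(u+\kappa(Wu-u^2)\big)=0. \tag{3.2}$$

Unless stated otherwise, $\partial_\tau$ is taken at fixed $z$ and inner products are in $dz$. A subscript $y$ indicates $dy$. The functions $Q,P$ and their derivatives are evaluated at $y$, and $L,L^\dagger$ act in $y$. Note that $\kappa D_z^{1/2}=D_y^{1/2}$. We write
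$$Q_\kappa=\kappa^{-1}Q,\qquad\text{so that}\qquad \partial_\tau Q_\kappa=-\kappa'\kappa^{-2}P'=-\kappa'\partial_zP.$$

Let $r=(z^2+\tau^4)^{1/2}$. For a weight $m(\tau,z)>0$, let $S(m)$ be the class of smooth functions for which all the norms
$$\|h\|_{m,k}=\max_{i+j\le k}\ \sup\ m^{-1}\tau^ir^j|\partial_\tau^i\partial_z^jh|$$
are finite. We use the same notation on subregions and for functions of $\tau$ alone. Equivalent norms are obtained from the vector fields $\tau\partial_\tau$, $z\partial_z$, $\tau^2\partial_z$.

If $\kappa\in S(\tau)$ and $\kappa\approx\tau$, then $r\approx\tau^2\langle y\rangle$. In the variables $(\tau,y)$ the same classes are then defined by the fields $\tau\partial_\tau$ and $\langle y\rangle\partial_y$.

### 3.2. The ansatz

Fix a Schwartz function $g_0$. The unknown is a smooth pair $X=(f(\tau,z),\kappa''(\tau))$ that vanishes for $\tau\ge\tau_0$. We recover $\kappa$ from $\kappa(0)=0$ and $\kappa'(0)=b$. Define
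$$\|X\|_k=\|f\|_{\tau^{-1/8}r^{-p},k}+\|\kappa''\|_{\tau^{-7/8},k}.$$
We assume that these norms are finite, that $\|X\|_0\le1$, and that $\tau_0\le\frac12$ and $8\tau_0^{1/8}\le b/2$. Then $|\kappa'-b|\le8\tau_0^{1/8}\le b/2$.

**Convention for Section 3.2.** For a function $h$ depending on $X$, the statement $h\in S(m)$ includes bounds
$$\|h\|_{m,k}\le C_k(\|X\|_{k+d})\qquad(k\ge0). \tag{3.3}$$
Here $d$ is independent of $k$, and the nondecreasing functions $C_k$ are independent of $X$ and $\tau_0$. Each operation below loses a fixed number of derivatives, and so preserves this property.

For $\Sigma$ vanishing near $\tau=1$, let
$$I\Sigma(\tau,z)=-\int_\tau^1\Sigma(\sigma,x+\sigma)\,d\sigma,\qquad x=z-\tau.$$
Then $(\partial_\tau+\partial_z)I\Sigma=\Sigma$. Define
$$a=\chi(\tau)\kappa',\qquad \Sigma=f+a\,\partial_zP,\qquad g=g_0(x)+I\Sigma,\qquad v=L^\dagger g,\qquad U=Q_\kappa+v. \tag{3.4}$$
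This ansatz comes from the factorization
$$\partial_\tau+\partial_zL=(\partial_\tau+\partial_z)L-\partial_\tau(L-1),$$
in which the last term will be of lower order as $\tau\to0$.

**Lemma 3.1.** *We have $g\in S(\langle z\rangle^{-p})$. There is also a constant $c_*=c_*(X)=O(1)$ such that*
$$g-c_*-aP\in S\big((r/\tau)^{1/4}\big). \tag{3.5}$$

*Proof.* Let $Z=\tau\partial_\tau+z\partial_z$. Then $ZI=I(Z+1)$ and $\partial_zI=I\partial_z$.

*Step 1: recovering all derivatives from $Z$.* On $\{z\le\tau/2\}$ we have $|x|\gtrsim\tau+r$, so $r/x$ and $\tau/x$ lie in $S(1)$. If $(\partial_\tau+\partial_z)h=F$, then
$$r\partial_zZ^jh=\frac rxZ^{j+1}h-\frac{\tau r}x(Z+1)^jF.$$
Induction on the number of factors $r\partial_z$ gives, on any part of this region,
$$|Z^jh|\lesssim m\ \text{ for all }j\quad\text{and}\quad\frac{\tau r}xF\in S(m)\qquad\Longrightarrow\qquad h\in S(m). \tag{3.6}$$

*Step 2: the first claim.* We have $\Sigma\in S(m_\Sigma)$ with $m_\Sigma=\tau^{-1/8}r^{-p}+\tau r^{-3/2}$. We claim that
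$$\int_0^1m_\Sigma(\sigma,x+\sigma)\,d\sigma\lesssim\langle x\rangle^{-p}. \tag{3.7}$$
This is clear for $|x|\ge2$. For $|x|\le2$, consider the window $|x+\sigma|\le|x|/2$. Outside it, $|x+\sigma|\ge\sigma/3$ and the integrand is $O(\sigma^{-3/4})$. Inside it, $\sigma\approx|x|$, and the two terms of $m_\Sigma$ contribute $O(|x|^{1/4})$ and $O(1)$.

It follows that $|Z^jg|\lesssim\langle z\rangle^{-p}$. On $\{z\le\tau/2\}$ we conclude by (3.6), because
$$\tau r|x|^{-1}m_\Sigma\lesssim\tau^{7/8}|x|^{-p}+\tau|x|^{-1}\lesssim\langle z\rangle^{-p}.$$
On $\{z\ge\tau/2\}$ we have $r\approx z\le x+\sigma$ along the path of integration. There (3.7) bounds $z^i\partial_z^iZ^jg$ directly.

*Step 3: the second claim.* Since $g,aP\in S(1)$, it suffices to consider $|z|\le\tau/2$. Write
$$g-aP=g_0+I\widetilde\Sigma,\qquad\widetilde\Sigma=f-\partial_\tau(aP).$$
We have $\partial_\tau(aP)\in S(\tau^{-1})$ everywhere. On $\{z\ge0\}$ we also have $\partial_\tau(aP)\in S(r^{-1/2})$, since $P\in S(\langle y\rangle^{-1/2})$ there. So for $|z|\le2$, the functions $\Sigma_j=(Z+1)^j\widetilde\Sigma$ satisfy
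$$|\Sigma_j|+r|\partial_z\Sigma_j|\lesssim\tau^{-1/8}r^{-p}+\tau^{-1}\mathbf 1_{z<0}.$$

Put $c_j=-\int_0^1\Sigma_j(\sigma,\sigma)\,d\sigma$. For $j\ge1$ the integrand is the derivative of $\sigma\Sigma_{j-1}(\sigma,\sigma)$, so $c_j=0$. Set $c_*=g_0(0)+c_0$.

We compare $I\Sigma_j$ with $c_j$. The range $\sigma\le4\tau$ contributes $O(\tau^{1/4}+|z|/\tau)$ to each integral. On $\sigma\ge4\tau$, the mean value theorem bounds the difference by $C\tau\int_{4\tau}^\infty\sigma^{-7/4}d\sigma\lesssim\tau^{1/4}$. Since $\tau^2\le r\lesssim\tau$, we obtain
$$|Z^j(g-c_*-aP)|\lesssim(r/\tau)^{1/4}\qquad(j\ge0).$$
Finally, $\tau^{-1/8}r^{3/8}+r/\tau\lesssim(r/\tau)^{1/4}$ in this region, so (3.6) applies. ∎

Let $q=(g,Q')_y/\|Q'\|_y^2$, and define
$$N=WU-U^2,\qquad n=\kappa(E*U-v^2).$$
The equation for $Q$ gives
$$U+\kappa N=Lv+n=g-qQ'+n. \tag{3.8}$$
Let $\mathcal R=U_\tau+\partial_z(U+\kappa N)$ be the error of $U$ in (3.2). For $\tau\le\frac12$ we have $g_\tau+g_z=f-\partial_\tau Q_\kappa$. Hence
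$$\mathcal R=f-\Psi_1-q\kappa^{-2}Q'',\qquad\text{where }\ \Psi_1=\partial_\tau(g-v)-n_z. \tag{3.9}$$
We also define
$$\Psi_2=\kappa''-\frac{2}{\mu^2\kappa}(\mathcal R,Q_\kappa). \tag{3.10}$$
The next lemma shows that the map $X\mapsto(\Psi_1,\Psi_2)$ gains a factor $\tau^{1/8}$.

**Lemma 3.2.** *On $\tau\le\frac12$ we have $\Psi_1\in S(r^{-p})$ and $\Psi_2\in S(\tau^{-3/4})$. Moreover,*
$$v\in S(\langle z\rangle^{-p}),\qquad g-v\in S(\tau r^{-p}),\qquad n\in S(\tau\langle z\rangle^{-p}). \tag{3.11}$$

*Proof.* The operator $L^\dagger$ commutes with $\partial_\tau$ at fixed $y$. Apply Lemma 2.2 with $\lambda=\kappa^2$. Since $\langle z\rangle^{-p}\langle y\rangle^{-1/2}\lesssim\tau r^{-p}$, this gives the first two claims in (3.11).

For the third, use (1.4), the bound $Q_\kappa\in S(\tau^2r^{-3/2})$, and
$$z\partial_z(E*h)=E*(zh_z)+(E+zE')*h.$$
These give $E*U\in S(\langle z\rangle^{-p})$, and hence the bound on $n$. As $\tau/r\le r^{-p}$, the claim for $\Psi_1$ follows.

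It remains to compute $(\mathcal R,Q_\kappa)$. The three terms
$$(\partial_\tau Q_\kappa,Q_\kappa),\qquad(\partial_zLv,Q_\kappa),\qquad(\partial_zE*Q_\kappa,Q_\kappa)$$
vanish. Since $\int r^{-1}\langle z\rangle^{-p}dz\lesssim\tau^{-1}$, we have $\kappa(E*v_z,Q_\kappa)\in S(\tau)$. Writing $V(\tau,y)=v(\tau,\kappa^2y)$, we get
$$(\mathcal R,Q_\kappa)=\kappa\frac d{d\tau}(V,Q)_y+\mathcal B(V)+S(\tau),\qquad \mathcal B(V)=(V^2,Q')_y-2\kappa'(yV_y,Q)_y. \tag{3.12}$$

Let $h=c_*+\kappa'P$ and $V_0=L^\dagger h$. By (3.5) and Lemma 2.2, $V-V_0\in S(\tau^{1/4}\langle y\rangle^{1/4})$. Since $\langle y\rangle^{1/4}Q\in L^1$, replacing $V$ by $V_0$ in (3.12) produces an error in $S(\tau^{1/4})$.

By (2.2), $(h,Q')_y=0$, so $LV_0=h$. Therefore
$$(V_0,Q)_y=-(h,P')_y=c_*\mu+\tfrac12\kappa'\mu^2. \tag{3.13}$$

We claim that $\mathcal B(V_0)=0$. Put $\Delta=h(+\infty)^2-h(-\infty)^2$. Lemma 2.2 gives $V_0-h=O(\langle y\rangle^{-1/2})$ and $\partial_yV_0=O(\langle y\rangle^{-3/2})$. The function $D^{1/2}V_0$ is the convolution of $\partial_yV_0$ with the odd kernel $c\operatorname{sgn}(y)|y|^{-1/2}$, so it is orthogonal to $\partial_yV_0$. Pairing $LV_0=h$ with $\partial_yV_0$ thus yields
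$$\tfrac12\Delta+(V_0^2,Q')_y=\Delta-\kappa'(P',V_0)_y.$$
Integration by parts gives $-2(y\partial_yV_0,Q)_y=(V_0,P'+Q)_y$. Hence
$$\mathcal B(V_0)=\tfrac12\Delta+\kappa'(V_0,Q)_y=\tfrac12\Delta-(h,\partial_yh)_y=0.$$
Together with (3.12) and (3.13), this shows that $(\mathcal R,Q_\kappa)=\frac12\mu^2\kappa\kappa''+S(\tau^{1/4})$. ∎

### 3.3. The fixed point

Define
$$\omega=\begin{cases}(\tau^2/r)^{1/2}+(r/\tau)^{1/4},&r\le\tau,\\ (\tau/r)^p,&r>\tau.\end{cases}$$
Note that $\|\tau^{-1}\omega\|\lesssim\tau^{-1/2}$.

**Proposition 3.3.** *For every sufficiently small $\tau_0$ there is an $X$ as in Section 3.2 such that, on $\tau\le\tau_0/2$,*
$$\mathcal R\in S(\tau^Mr^{-p})\quad\text{for every }M. \tag{3.14}$$
*In the same range $\kappa''\in S(\tau^{-3/4})$, the bounds (3.11) hold, and*
$$\|v_\tau\|+\tau\|v_{\tau\tau}\|\lesssim\tau^{-1/2},\qquad\|N+\kappa^{-1}Q_\kappa\|\lesssim\tau^{-1/4}, \tag{3.15}$$
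$$\psi:=\partial_\tau(U+\kappa N)\in S(\tau^{-1}\omega). \tag{3.16}$$

*Proof.* Let $d$ be a loss as in (3.3) for Lemma 3.2, and put $\gamma=1/(16(d+1))$.

*The mollifier.* Use the coordinates $s=(s_1,s_2)=(-\log\tau,\operatorname{arsinh}(z/\tau^2))$. Then
$$\partial_{s_1}=-\tau\partial_\tau-2z\partial_z,\qquad\partial_{s_2}=r\partial_z.$$
So if $m$ is a product of powers of $\tau$ and $r$, the norm $\|h\|_{m,k}$ is equivalent to the $C^k$ norm of $h/m$ in $s$.

Choose a real Schwartz function $\phi$ on $\mathbb R^2$ with $\widehat\phi=1$ near $0$. Let $\phi_\epsilon=\epsilon^{-2}\phi(\cdot/\epsilon)$, and for $s_1\ge0$ set
$$\mathcal Sh(s)=(\phi_\epsilon*h)(s)\big|_{\epsilon=\tau^\gamma}.$$
A derivative falling on $\epsilon$ replaces $\phi$ by a Schwartz function all of whose moments vanish. Putting at most $d+1$ of the other derivatives on the kernel, we get
$$|\partial^\nu\mathcal Sh|\lesssim\tau^{-1/16}\|h\|_{C^k}\qquad(|\nu|\le k+d+1). \tag{3.17}$$
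If all derivatives of $h$ are bounded, Taylor's formula gives
$$|\partial^\nu(\mathcal Sh-h)|\lesssim_{h,\nu,M}\tau^M\qquad\text{for all }\nu,M. \tag{3.18}$$

*The fixed point.* Define
$$\Phi(X)=\chi(\tau/\tau_0)\Big(r^{-p}\,\mathcal S\big[\chi(2\tau)r^p\Psi_1\big],\ \ \tau^{-3/4}\,\mathcal S\big[\chi(2\tau)\tau^{3/4}\Psi_2\big]\Big),$$
where the bracketed functions are extended by zero to $\tau\ge\frac12$. The second component depends only on $\tau$. By Lemma 3.2 and (3.17),
$$\|\Phi(X)\|_{k+d+1}\le\tau_0^{1/16}C_k(\|X\|_{k+d})\qquad(k\ge0),$$
with $C_k$ independent of $\tau_0$.

Take $\tau_0$ so small that $\tau_0^{1/16}C_0(1)\le1$. Put $M_d=1$ and $M_{k+d+1}=C_k(M_{k+d})$. Then $\Phi$ maps the set
$$\mathcal K=\{X:\ X=0\text{ for }\tau\ge\tau_0,\quad\|X\|_j\le M_j\text{ for all }j\ge d\}$$
into itself. This set is nonempty, convex, and compact for locally uniform convergence of all derivatives.

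The map $\Phi$ is continuous on $\mathcal K$. Indeed, along a convergent sequence in $\mathcal K$, all the weighted bounds above are uniform. The integrals defining $\kappa$, $I$, $G$, $E*$, $\mathcal S$ and the inner products therefore converge by dominated convergence. The function $Q\,Gg_1$ in Lemma 2.2 converges in $L^2$ for the same reason. At each step, the uniform derivative bounds upgrade the convergence to $C^\infty_{\rm loc}$.

By the Schauder–Tychonoff theorem, $\Phi$ has a fixed point $X\in\mathcal K$.

*Its properties.* On $\tau\le\tau_0/2$, (3.18) gives
$$f-\Psi_1\in S(\tau^Mr^{-p}),\qquad\kappa''-\Psi_2\in S(\tau^M)\qquad\text{for all }M.$$
In particular $f\in S(r^{-p})$ and $\kappa''\in S(\tau^{-3/4})$. By (3.10), $(\mathcal R,Q_\kappa)\in S(\tau^M)$ for all $M$. On the other hand, (3.9) gives
$$(\mathcal R,Q_\kappa)=(f-\Psi_1,Q_\kappa)+q\kappa^{-1}\|Q'\|_y^2.$$
Hence $q\in S(\tau^M)$ for all $M$, and (3.14) follows.

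Next, $g_\tau=\Sigma-g_z\in S(r^{-1}+r^{-p})$. On $r\le\tau$, (3.5) gives
$$\tau g_\tau\in S\big(\tau^{1/4}+\langle y\rangle^{-1/2}+(r/\tau)^{1/4}\big).$$
Together these show that $g_\tau\in S(\tau^{-1}\omega)$. Now (3.16) follows from (3.8) and (3.11).

By (3.11) again, $v_\tau$ belongs to both $S(\tau^{-1})$ and $S(r^{-1}+r^{-p})$. This gives the first bound in (3.15). The second follows from
$$\kappa N+Q_\kappa=(g-v)-qQ'+n\in S(\tau r^{-p})$$
and $\|r^{-p}\|\lesssim\tau^{-1/4}$. ∎

From now on $X$ is fixed. Since $p>\frac12$, $U$ is smooth in $\tau$ with values in $H^\infty$. All Sobolev norms of $\mathcal R$ and its $\tau$-derivatives are $O(\tau^M)$ for every $M$. We also have
$$\|U\|+\|v\|_{L^\infty}\lesssim1,\qquad\|\partial_z^jv\|\lesssim\tau^{1-2j}\quad(j\ge1). \tag{3.19}$$

## 4. Polynomial growth of the linearized flow

Let
$$\mathcal L=1+\kappa(W-2U)=L+\kappa(E*{}-2v).$$
This operator is symmetric, and $\|\mathcal Lh\|\lesssim\|h\|+\tau^2\|h_z\|$.

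**Proposition 4.1.** *There are $\tau_1,A,C>0$ with the following property. Let $0<\tau_*<\tau'\le\tau_1$, and let $\varepsilon\in C^1([\tau_*,\tau'];H^\infty)$ solve*
$$\varepsilon_\tau+\partial_z\mathcal L\varepsilon=F,\qquad\varepsilon(\tau_*)=0.$$
*Then for $\tau\in[\tau_*,\tau']$,*
$$\|\varepsilon(\tau)\|\le C\sup_{\tau_*\le\sigma\le\tau}\sigma^{-A}\|F(\sigma)\|_{H^1}.$$

*Proof.* Primes on scalar quantities denote $d/d\tau$.

**Step 1: removing the symmetries.** Direct differentiation gives
$$\mathcal LU_z=\mathcal R-U_\tau,\qquad\mathcal LU_\tau=\psi-\kappa'N,\qquad N_\tau+\mathcal LN_z=(W-2U)\mathcal R. \tag{4.1}$$
Moreover $(N,U_z)=0$ and $(N,U_\tau)=(N,\mathcal R)$.

Space and time translations give two approximate solutions of the linearized equation:
$$(\partial_\tau+\partial_z\mathcal L)U_z=\mathcal R_z,\qquad(\partial_\tau+\partial_z\mathcal L)\frac{U_\tau+U_z}\kappa=(\partial_\tau+\partial_z)\frac{\mathcal R}\kappa.$$

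Let $\theta_1=\kappa^{-1}Q'$ and $\theta_2=\kappa^{-1}P'$. They are orthogonal and have constant nonzero norms. By (3.15) and (3.19),
$$\|\kappa^2U_z-\theta_1\|+\|(\kappa/\kappa')U_\tau+\theta_2\|\lesssim\tau^{1/2}. \tag{4.2}$$
So for small $\tau$ there is a unique decomposition
$$\varepsilon=\eta+\alpha_1U_z+\alpha_2\kappa^{-1}(U_\tau+U_z),\qquad\eta\perp\theta_1,\theta_2.$$
With $\nu_2=-\alpha_2'/\kappa$ and $\nu_1=\nu_2-\alpha_1'$, we have
$$\eta_\tau+\partial_z\mathcal L\eta=\nu_1U_z+\nu_2U_\tau+\widetilde F,\qquad\|\widetilde F\|_{H^1}\lesssim\|F\|_{H^1}+|\alpha_1|+|\alpha_2|. \tag{4.3}$$
Consequently, for any $\theta\in C^1_\tau H^\infty$,
$$(\eta,\theta)'=(\eta,\theta_\tau+\mathcal L\theta_z)-\nu_1(U,\theta_z)+\nu_2(U_\tau,\theta)+(\widetilde F,\theta). \tag{4.4}$$

Define
$$Y^2=\|\eta\|^2+\kappa\|D^{1/4}\eta\|^2+(\eta,N)^2,\qquad Y_+=Y+\|\widetilde F\|_{H^1}.$$
Take $\theta=\theta_i$ in (4.4). The left side vanishes, and the first term on the right is $O(\tau^{-2}Y)$. By (4.2),
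$$|\nu_1|+\tau|\nu_2|\lesssim Y_+. \tag{4.5}$$

**Step 2: the energy.** Taking $\theta=N$ in (4.4) and using (4.1), we get $|(\eta,N)'|\lesssim\tau^{-1}Y_+$.

Also $\partial_\tau\mathcal L=\kappa'W-2\partial_\tau(\kappa U)$, and $|\partial_\tau(\kappa U)|\lesssim\tau^{-1}$. So the quadratic form of $\partial_\tau\mathcal L$ at $\eta$ is $O(\tau^{-1}Y^2)$. Put
$$\mathcal H=\tfrac12(\mathcal L\eta,\eta)+(\eta,N)^2.$$
Using (4.1), (4.3), (4.5) and $\|U_\tau\|\lesssim\tau^{-1}$, we find
$$\mathcal H'=\nu_2(\eta,\psi)+O(\tau^{-1}YY_+). \tag{4.6}$$
By (3.15), $|(\eta,Q_\kappa)|\lesssim\tau^{3/4}Y$. Lemma 2.1 therefore gives $\mathcal H\approx Y^2$ for small $\tau$.

The term $\nu_2(\eta,\psi)$ is too large to estimate directly. We will write it as the derivative of a small quadratic form, up to an acceptable error.

**Step 3: dyadic decomposition.** Let $\vartheta\in(0,\frac12)$ be small, and assume $\tau\le\vartheta$. Implicit constants are independent of $\vartheta$ until it is fixed in Step 5. Put $\rho_j=2^{-j}\vartheta\tau$ and
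$$\psi_0=(1-\chi(r/\rho_0))\psi,\qquad\psi_j=\big(\chi(r/\rho_{j-1})-\chi(r/\rho_j)\big)\psi\quad(j\ge1).$$
Then $\psi=\sum_j\psi_j$, and $\psi_j$ is supported in $\{r\ge\rho_j/2\}$. Since $r\ge\tau^2$, only indices with $\rho_j\ge\tau^2/2$ contribute. In particular the sum is locally finite in $\tau$. We consider only these indices.

Set
$$\omega_0=\vartheta^{-1/2},\qquad\omega_j=(\tau^2/\rho_j)^{1/2}+(\rho_j/\tau)^{1/4}\quad(j\ge1),\qquad A_j=\tau^{-1}\rho_j^{1/2}\omega_j.$$
Then $\sum_{j\ge1}\omega_j\lesssim1$. By (3.16),
$$\|\psi_j\|+\tau\|\partial_\tau\psi_j\|+\rho_j\|\partial_z\psi_j\|+\rho_j^2\|\partial_z^2\psi_j\|\lesssim A_j.$$

Let $K_j=(\eta,\psi_j)$ and $e_j=(v_\tau,\psi_j)$. The $L^2$ norm of $\partial_\tau Q_\kappa$ on $\{r\ge\rho_j/2\}$ is $O(\tau/\rho_j)$. Hence (3.15), (4.4) and (4.5) give
$$|K_j|\lesssim A_jY,\qquad|K_j'-e_j\nu_2|\lesssim\rho_j^{-1}A_jY_+,\qquad|e_j|+\tau|e_j'|\lesssim\tau^{-1/2}A_j. \tag{4.7}$$

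**Step 4: an approximate primitive of $\nu_2$ at each scale.** Let $\Theta_j=\chi(z/\rho_j)P$. Then
$$\|\Theta_j\|+\tau\|\partial_\tau\Theta_j\|\lesssim\rho_j^{1/2}.$$
Also $\partial_z\Theta_j=\kappa^{-2}P'+h_j$, where $\|h_j\|+\tau^2\|\partial_zh_j\|\lesssim\rho_j^{-1/2}$.

By (2.2) and (3.15),
$$\mathcal L(\kappa^{-2}P')=-\kappa^{-1}Q_\kappa+O_{L^2}(1)=N+O_{L^2}(\tau^{-1/4}).$$
By (2.2) again,
$$(U,\kappa^{-2}P')=(v,\kappa^{-2}P')=O(1),\qquad(\partial_\tau Q_\kappa,\Theta_j)=\tfrac12\kappa'\mu^2+O(\tau\rho_j^{-1/2}).$$
Insert these estimates in (4.4) and use $\rho_j\le\tau$. This gives
$$(\eta,\Theta_j)'=d_j\nu_2+O(\rho_j^{-1/2}Y_+),\qquad d_j=\tfrac12\kappa'\mu^2+(v_\tau,\Theta_j).$$

By (3.15), $|(v_\tau,\Theta_j)|\lesssim\vartheta^{1/2}$ and $|d_j'|\lesssim\tau^{-1}$. So $d_j\approx1$ when $\vartheta$ is small, and $J_j=(\eta,\Theta_j)/d_j$ satisfies
$$|J_j|\lesssim\rho_j^{1/2}Y,\qquad|J_j'-\nu_2|\lesssim\rho_j^{-1/2}Y_+. \tag{4.8}$$

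**Step 5: the corrected energy.** Let $\mathcal C_j=J_jK_j-\frac12e_jJ_j^2$. Then
$$\mathcal C_j'-\nu_2K_j=(J_j'-\nu_2)(K_j-e_jJ_j)+J_j(K_j'-e_j\nu_2)-\tfrac12e_j'J_j^2.$$
By (4.7) and (4.8),
$$|\mathcal C_j'-\nu_2K_j|\lesssim\tau^{-1}\omega_jYY_+,\qquad|\mathcal C_j|\lesssim\omega_j(\rho_j/\tau)Y^2.$$
In particular $\sum_j|\mathcal C_j|\lesssim\vartheta^{1/2}Y^2$.

Now fix $\vartheta$ so small that $\mathcal F=\mathcal H-\sum_j\mathcal C_j\approx Y^2$. By (4.6), $|\mathcal F'|\lesssim\tau^{-1}YY_+$. By (4.5), $|\alpha_1'|+|\alpha_2'|\lesssim\tau^{-1}Y_+$. So $\mathcal G=\mathcal F+\alpha_1^2+\alpha_2^2$ satisfies
$$\mathcal G'\le C\tau^{-1}\big(\mathcal G+\|F\|_{H^1}^2\big),\qquad\mathcal G(\tau_*)=0.$$
Gronwall's inequality gives
$$\mathcal G(\tau)\le C\int_{\tau_*}^\tau(\tau/\sigma)^C\|F(\sigma)\|_{H^1}^2\,\frac{d\sigma}\sigma.$$
Since $\|\varepsilon\|\lesssim\tau^{-3}\mathcal G^{1/2}$, the proposition follows. ∎

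## 5. The exact solution

The function $u=U+\varepsilon$ solves (3.2) if and only if
$$\varepsilon_\tau+\partial_z\mathcal L\varepsilon=\kappa\partial_z(\varepsilon^2)-\mathcal R. \tag{5.1}$$
The standard $H^k$ estimate for (5.1) loses a factor $e^{C/\tau_*}$, because $\kappa\|U_z\|_{L^\infty}\approx\tau^{-2}$. A modified energy reduces this loss to a power.

**Lemma 5.1.** *For each integer $k\ge2$ there are $B_k,C_k$ with the following property. Let $\varepsilon$ be an $H^\infty$ solution of (5.1) on $[\tau_*,\tau']\subset(0,\tau_1]$, with $\varepsilon(\tau_*)=0$ and $\|\varepsilon\|_{H^2}\le1$. Then*
$$\|\varepsilon(\tau)\|_{H^k}\le C_k\sup_{\tau_*\le\sigma\le\tau}\sigma^{-B_k}\big(\|\varepsilon(\sigma)\|+\|\mathcal R(\sigma)\|_{H^k}\big).$$

*Proof.* Let $\zeta=\partial_z^k\varepsilon$ and $\theta=\langle D\rangle^{-1/4}\zeta$. Below, $B$ denotes exponents depending on $k$. We write $\mathrm{Err}$ for any term bounded by a constant times
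$$\|\varepsilon\|_{H^k}^2+\tau^{-B}\|\varepsilon\|_{H^k}\big(\|\varepsilon\|_{H^{k-1/4}}+\|\mathcal R\|_{H^k}\big).$$

The equation for $\zeta$ is
$$\zeta_\tau+\zeta_z+\kappa\partial_zW\zeta=\kappa\partial_z^{k+1}(2U\varepsilon+\varepsilon^2)-\partial_z^k\mathcal R.$$
We use the Leibniz rule and the standard estimate $\|\partial_z^k(\varepsilon\varepsilon_z)-\varepsilon\zeta_z\|\lesssim\|\varepsilon_z\|_{L^\infty}\|\varepsilon\|_{H^k}$. They give
$$\frac d{d\tau}\|\zeta\|^2=(4k+2)\kappa\int U_z\zeta^2+\mathrm{Err}, \tag{5.2}$$
and also
$$\partial_z^{k+1}(2U\varepsilon+\varepsilon^2)=2u\zeta_z+O_{L^2}(\tau^{-B}\|\varepsilon\|_{H^k}).$$

We need two elementary inequalities:
$$\big|\langle\xi\rangle^{-1/4}-\langle\xi'\rangle^{-1/4}\big|\,|\xi'|\lesssim|\xi-\xi'|,$$
$$\Big|\xi|\xi|^{1/2}-\xi'|\xi'|^{1/2}-\tfrac32(\xi-\xi')\langle\xi\rangle^{1/4}\langle\xi'\rangle^{1/4}\Big|\lesssim\langle\xi-\xi'\rangle^2.$$
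The first is trivial for $|\xi'|\le2|\xi-\xi'|$, and the second for $|\xi'|\le2\langle\xi-\xi'\rangle$. In the remaining ranges they follow from Taylor's formula.

By Young's inequality, the first gives $\|[\langle D\rangle^{-1/4},u]\zeta_z\|\lesssim\|u\|_{H^2}\|\zeta\|$. Therefore
$$\big(U\theta,\langle D\rangle^{-1/4}(u\zeta_z)\big)=-\tfrac12\int(Uu)_z\theta^2+\mathrm{Err}=\mathrm{Err}.$$
The second gives
$$-2(U\theta,\partial_zD^{1/2}\theta)=([\partial_zD^{1/2},U]\theta,\theta)=\tfrac32\int U_z\zeta^2+O(\|U\|_{H^3}\|\theta\|^2).$$
By (1.4), $\partial_zE*$ is bounded on $L^2$. The term $\int(U_\tau+U_z)\theta^2$ is also of the form $\mathrm{Err}$. Hence
$$\frac d{d\tau}\int U\theta^2=\tfrac32\kappa\int U_z\zeta^2+\mathrm{Err}. \tag{5.3}$$

By (5.2) and (5.3), the modified energy
$$\mathcal E_k=\|\zeta\|^2-\frac{8k+4}3\int U\theta^2$$
satisfies $\mathcal E_k'=\mathrm{Err}$. Interpolating $H^{k-1/4}$ between $L^2$ and $H^k$, and increasing $B$, we obtain
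$$\big|\mathcal E_k-\|\zeta\|^2\big|\le\tfrac12\|\zeta\|^2+C\tau^{-B}\|\varepsilon\|^2,\qquad\mathcal E_k'\le C\mathcal E_k+C'\tau^{-B}\big(\|\varepsilon\|^2+\|\mathcal R\|_{H^k}^2\big).$$
Gronwall's inequality completes the proof. ∎

### Proof of Theorem 1.1

We use the classical local theory, which needs only the skew-adjointness of the multiplier $\partial_xW$ (see [ABFS]). Every $H^\infty$ datum gives a unique local $H^\infty$ solution of (1.3), in either time direction. The solution continues as long as its $H^2$ norm stays bounded.

**Construction.** For small $\tau_*>0$, solve (3.2) for $\tau\ge\tau_*$ with $u(\tau_*)=U(\tau_*)$. Let $\varepsilon=u-U$.

Suppose $\|\varepsilon\|_{H^2}\le\min(1,K\tau^M)$ on $[\tau_*,\tau']\subset(0,\tau_1]$. By (3.14), the right side of (5.1) is then $O(\tau^{2M})$ in $H^1$. Proposition 4.1 and Lemma 5.1 give
$$\|\varepsilon\|_{H^k}\le C(k,K,M)\,\tau^{2M-A-B_k}\qquad\text{whenever }2M\ge A+B_k. \tag{5.4}$$
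The constant does not depend on $\tau_*$ or $\tau'$.

Take $K=1$ and $M=A+B_2+1$. Then (5.4) improves the hypothesis to $\|\varepsilon\|_{H^2}\le\frac12\tau^M$ for $\tau\le\tau_2$, where $\tau_2>0$ is independent of $\tau_*$. By continuity, the solution exists on $[\tau_*,\tau_2]$ and satisfies this bound. Iterating (5.4) gives
$$\|\varepsilon(\tau)\|_{H^k}\le C_{k,M}\tau^M\qquad\text{for all }k,M, \tag{5.5}$$
uniformly in $\tau_*$.

The equation bounds $\varepsilon_\tau$ in every $H^k$, locally uniformly in $\tau$. So along a sequence $\tau_*\to0$, the functions $\varepsilon$ converge in $C_{\rm loc}((0,\tau_2];H^k_{\rm loc})$, and weakly in $H^k$ at each $\tau$, for every $k$. The limit solves (5.1) on $(0,\tau_2]$ and satisfies (5.5). By the equation, it is smooth in $\tau$ with values in $H^\infty$.

**The rates.** Return to $(t,x)$ by (3.1). We obtain a solution of the stated form, with
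$$\lambda=\kappa^2,\qquad x(t)=-\tau,\qquad w=v+\varepsilon.$$
Since $\kappa\sim b\tau$, $T-t\sim b\tau^2/2$ and $\ell=2b$, property 1 holds. By (3.19), (5.5) and interpolation, $w$ is bounded and $\lambda^s\|D^sw\|\to0$ for every $s>0$.

**The limit profile.** By (3.11), $\|v-g\|\lesssim\tau^{3/4}$. So (3.7) and dominated convergence give
$$w(t)\to u^*\ \text{ in }L^2,\qquad u^*(x)=g_0(x)-\int_0^1\Sigma(\sigma,x+\sigma)\,d\sigma.$$

Let $x\to0$. Outside the window $|x+\sigma|\le|x|/2$, the integrand is $O(\sigma^{-3/4})$. This part of the integral tends to $\int_0^1\Sigma(\sigma,\sigma)\,d\sigma$ from either side. For $x>0$ the window is empty.

For $x<0$, the term $f$ contributes $O(|x|^{1/4})$ in the window. In the term $a\kappa^{-2}P'$, substitute $\sigma=|x|+\kappa(|x|)^2y'$. The resulting integrand is $O(\langle y'\rangle^{-3/2})$ and tends pointwise to $bP'(y')$. Its integral therefore tends to $-b\mu$. Thus $u^*(0-)-u^*(0+)=b\mu$, which is property 3.

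**The choice of $g_0$ and $\tau_0$.** Define
$$w_b(x)=-\int_0^1\frac{\chi(\sigma)}{b\sigma^2}\,P'\Big(\frac{x+\sigma}{b^2\sigma^2}\Big)\,d\sigma.$$
This function does not depend on $g_0$, and it lies in $L^2$ by (3.7). Choose the Schwartz function $g_0$ so that $\|g_0+w_b-\varphi\|<\delta/3$.

As $\tau_0\to0$, we have $f\to0$, $\kappa\to b\tau$ and $\kappa'\to b$ pointwise. The bound $|\Sigma|\lesssim m_\Sigma$ is uniform, because $\|X\|_0\le1$. By (3.7), $u^*\to g_0+w_b$ in $L^2$. Fix $\tau_0$ so that $\|u^*-\varphi\|<2\delta/3$.

Finally, restrict the solution to a sufficiently short interval before the blow-up time, and translate time so that this interval is $[0,T)$. Then $T<\delta$ and $\sup_t\|w(t)-\varphi\|<\delta$. ∎

## References

[ABFS] L. Abdelouhab, J. Bona, M. Felland, J.-C. Saut, *Nonlocal models for nonlinear, dispersive waves*, Physica D 40 (1989).

[BW] J. Bourgain, W. Wang, *Construction of blowup solutions for the nonlinear Schrödinger equation with critical nonlinearity*, Ann. Scuola Norm. Sup. Pisa 25 (1997).

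[CCG] A. Castro, D. Córdoba, F. Gancedo, *Singularity formations for a surface wave model*, Nonlinearity 23 (2010).

[FL] R. Frank, E. Lenzmann, *Uniqueness of non-linear ground states for fractional Laplacians in $\mathbb R$*, Acta Math. 210 (2013).

[H] V. M. Hur, *Wave breaking in the Whitham equation*, Adv. Math. 317 (2017).

[HITW] J. Hunter, M. Ifrim, D. Tataru, T. K. Wong, *Long time solutions for a Burgers–Hilbert equation via a modified energy method*, Proc. Amer. Math. Soc. 143 (2015).

[K] I. Kadar, *Smooth finite time singularity formation without quantization*, arXiv:2603.14985.

[KLPS] C. Klein, F. Linares, D. Pilod, J.-C. Saut, *On Whitham and related equations*, Stud. Appl. Math. 140 (2018).

[KMR] C. Kenig, Y. Martel, L. Robbiano, *Local well-posedness and blow-up in the energy space for a class of $L^2$ critical dispersion generalized Benjamin–Ono equations*, Ann. Inst. H. Poincaré C 28 (2011).

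[KP] H. Kalisch, D. Pilod, *On the local well-posedness for a full-dispersion Boussinesq system with surface tension*, Proc. Amer. Math. Soc. 147 (2019).

[KS] C. Klein, J.-C. Saut, *A numerical approach to blow-up issues for dispersive perturbations of Burgers' equation*, Physica D 295–296 (2015).

[KST] J. Krieger, W. Schlag, D. Tataru, *Renormalization and blow up for charge one equivariant critical wave maps*, Invent. Math. 171 (2008).

[LPS] F. Linares, D. Pilod, J.-C. Saut, *Dispersive perturbations of Burgers and hyperbolic equations I: local theory*, SIAM J. Math. Anal. 46 (2014).

[M] F. Merle, *Construction of solutions with exactly $k$ blow-up points for the Schrödinger equation with critical nonlinearity*, Comm. Math. Phys. 129 (1990).

[MM] Y. Martel, F. Merle, *Blow up in finite time and dynamics of blow up solutions for the $L^2$-critical generalized KdV equation*, J. Amer. Math. Soc. 15 (2002).

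[MMR] Y. Martel, F. Merle, P. Raphaël, *Blow up for the critical generalized Korteweg–de Vries equation I*, Acta Math. 212 (2014).

[MP1] Y. Martel, D. Pilod, *Construction of a minimal mass blow up solution of the modified Benjamin–Ono equation*, Math. Ann. 369 (2017).

[MP2] Y. Martel, D. Pilod, *Continuum of finite point blowup rates for the critical generalized Korteweg–de Vries equation*, arXiv:2601.20801.

[MPV] L. Molinet, D. Pilod, S. Vento, *Low regularity well-posedness of nonlocal dispersive perturbations of Burgers' equation*, arXiv:2506.17801.

[OP] S.-J. Oh, F. Pasqualotto, *Gradient blow-up for dispersive and dissipative perturbations of the Burgers equation*, arXiv:2107.07172.

[SW] J.-C. Saut, Y. Wang, *The wave breaking for Whitham-type equations revisited*, arXiv:2006.03803.
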